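\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newlist{enumalpha}{enumerate}{1}
\setlist[enumalpha,1]{label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\quad}

\title{Counting wild solvable extensions}
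\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global function field and let $G$ be a finite solvable group, whose order may be divisible by the characteristic.
We prove the weak form of Malle's conjecture for $G$-extensions of $K$, with the exponent predicted by Darda and Yasuda.
The constant field is arbitrary, and the extensions can be counted by discriminant or by several height functions at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$ with constant field $\F_q$, and let $G$ be a nontrivial finite group. As in \cite{Gun26}, a \emph{sub-$G$-extension} of $K$ is a continuous homomorphism $\varphi:\Gamma_K\to G$. We call it a \emph{regular $G$-extension} if it is surjective and the field it cuts out has constant field $\F_q$.

The weak form of Malle's conjecture \cite{Mal} predicts $X^{a+o(1)}$ extensions of discriminant at most $X$, for an exponent $a$ determined by the action of $G$. If $p$ divides $|G|$, Malle's exponent has to be modified. Darda and Yasuda \cite{DY1} have proposed a replacement, which involves the dimensions of moduli spaces of local extensions.

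For groups of order coprime to $p$, the count is known if $G$ is abelian (see \cite{Wri}), and over $\F_q(t)$ if $q$ is large in terms of $G$ (see \cite{ETW,LL,San}). In the wild case, there are results for abelian groups (see \cite{Pot,DY2} for the discriminant of $p$-extensions, \cite{Lag,He} for the conductor, and \cite{Gun24,Gun26} for exact and multivariate formulas) and for certain $p$-groups of nilpotency class two (see \cite{GS25,GS26}). Nonabelian groups allowing both tame and wild ramification are much less understood. Already for $C_p\rtimes C_{p-1}$, the recent papers \cite{KMu,Seg} treat the local problem and leave the global one open.

In this article, we determine the exponent for all solvable groups and all $K$.

The \emph{type} of a homomorphism $\varphi:\Gamma_{\F_Q((t))}\to G$, for $Q$ a power of $p$, is the filtration $(\varphi(\Gamma^v))_{v\geq0}$ by the images of the ramification groups in upper numbering, up to conjugation. Let $\T$ be the set of all ramified types. For $\sigma\in\T$, let $c(\sigma)$ be one plus the last jump of the filtration, let $M_\sigma(Q)$ be the number of homomorphisms of type $\sigma$, and let
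\[
	d(\sigma):=\limsup_{Q\to\infty}\frac{\log M_\sigma(Q)}{\log Q}.
\]
This integer is the number of moduli of local extensions of type $\sigma$ (see Theorem~\ref{thm:local}). A \emph{height function} is a function $h:\T\to\R_{>0}$ with $h(\sigma)\gg c(\sigma)$. Examples are the discriminant exponent of any faithful permutation representation of $G$, the Artin conductor of any faithful complex representation, and, for $p$-groups, the last jump. We put
\[
	h(\varphi):=\sum_{P\textnormal{ ramified in }\varphi}h(\textnormal{type of $\varphi$ at }P)\cdot\deg(P)
	\qquad\textnormal{and}\qquad
	a(h):=\sup_{\sigma\in\T}\frac{1+d(\sigma)}{h(\sigma)}.
\]
The number $a(h)$ is finite and is the exponent of Darda and Yasuda.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
	Let $G$ be a nontrivial finite solvable group, $K$ a global function field, and $h$ a height function. Then,
	\[
		|\{\varphi\textnormal{ regular $G$-extension of }K: h(\varphi)\leq n\}|=q^{a(h)n+o(n)}
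		\qquad\textnormal{for }n\to\infty.
	\]
\end{theorem}

If $p\nmid|G|$, then $d(\sigma)=0$ for all $\sigma$, and we obtain Malle's original exponent for every $q$. If $h$ is the discriminant exponent of a solvable permutation group containing a transposition, then Serre's mass formula gives $a(h)=1$ in every characteristic.

Theorem~\ref{thm:intro} is the case $r=1$ of a multivariate statement. For height functions $h_1,\dots,h_r$ and $x\in\R_{>0}^r$, let
\[
	A(x):=\sup\Big\{\sum_{\sigma}(1+d(\sigma))y_\sigma\ :\ \sum_\sigma h_j(\sigma)y_\sigma\leq x_j\textnormal{ for }j=1,\dots,r\Big\},
\]
where $(y_\sigma)_{\sigma\in\T}$ runs through the finitely supported families of nonnegative real numbers.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro-multi}
	If $G$ is solvable, the number of regular $G$-extensions $\varphi$ of $K$ with $h_j(\varphi)\leq x_jn$ for all $j$ is $q^{A(x)n+o(n)}$.
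\end{theorem}

Darda and Yasuda also predict the power of $n$ hidden in the factor $q^{o(n)}$. We do not prove that part of their conjecture.

\subsection*{Notation}

For a place $P$, we write $K_P$ for the completion, $Q_P=q^{\deg(P)}$, and $\varphi_P$ for the restriction of a homomorphism or cohomology class $\varphi$ to a fixed decomposition group $\Gamma_{K_P}$. A local homomorphism is \emph{totally ramified} if its image equals the image of inertia.

From Corollary~\ref{cor:cheb} on, the data depend on a parameter $n\to\infty$. A set of $O(1)$ places is \emph{sparse} if its total degree is $O(n)$ and \emph{negligible} if its total degree is $o(n)$. A Galois extension of $K$ is \emph{moderate} if it has bounded degree, is unramified outside a sparse set, and has bounded last jumps. It then has genus $O(n)$. A homomorphism is moderate if the field it cuts out is. All estimates are uniform: they depend only on $K$, on the fixed groups and parameters, and on the constants implied in the hypotheses.

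\subsection*{Strategy of proof}

The main point is the lower bound. We show that local extensions at places of total degree $n$ can be realized by one global extension, provided that we give up a small fraction of the places and allow further ramification of degree $o(n)$ (Theorem~\ref{thm:grunwald}). The proof builds on Shafarevich's shrinking process and on Neukirch's construction of auxiliary primes; see \cite[\S\S9.5--9.6]{NSW}. We attach the generators that are shrunk to the prescribed places, and we choose the shrinking map so that it kills very few of them. For number fields, the Grunwald problem for solvable groups was recently solved, up to the Brauer--Manin obstruction, by Demeio \cite{Dem26}. For counting, it is essential to control the auxiliary ramification.

That control comes from a subexponential bound for torsion in class groups (Theorem~\ref{thm:torsion}). We prove it using polynomials of bounded weight in many Hasse derivatives. The usefulness of such polynomials was discovered by Demailly \cite{Dem11} for jet differentials and by Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ} for list decoding.

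As in the work of Alberts \cite{Alb} on number fields, the torsion bound also reduces the upper bound to a local problem. We solve that problem in Section~\ref{sn:local} by repeated rescaling, in the spirit of Yomdin \cite{Yom}.

\section{Local extensions}\label{sn:local}

\subsection{Charts}

Fix $Q$ and $N$. Let $\O=\F_Q[[t]]$ and let $\cA=\O\langle x_1,\dots,x_N\rangle$ be the ring of power series whose coefficients tend to zero. A \emph{chart} is a map $\omega:\O^N\to\O^N$ composed of maps of two kinds: elements of $\cA^N$ having an inverse map in $\cA^N$, and maps $x\mapsto a+(t^{k_1}x_1,\dots,t^{k_N}x_N)$ with $k_i\geq0$. Its \emph{index} $\kappa$ is the sum of all exponents $k_i$ that occur. The image of $\omega$ is open and has measure $Q^{-\kappa}$. For every $M$, the induced map on $(\overline\F_p[t]/t^M)^N$ has fibers of dimension at most $\kappa$, so its image has codimension at most $\kappa$.

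\begin{lemma}\label{lem:zeros}
	The zero set in $\O^N$ of any $g\in\cA$ is covered by countably many sets $\omega(\O^r\times0)$, where $0\leq r\leq N$ and $\omega$ is a chart with $g\circ\omega\in(x_{r+1},\dots,x_N)$.
\end{lemma}
\begin{proof}
	We may assume $g\neq0$. We build an ascending chain of ideals in the Noetherian domain $\cA[1/t]$, starting with $(g)$. Let $I\neq(1)$ be the current ideal. If $I$ is not stable under partial derivatives, we adjoin the partial derivatives of a finite set of generators. If it is stable, then it is generated by series in $x_1^p,\dots,x_N^p$, because the operators $x_i$ and $\partial/\partial x_i$ generate all endomorphisms of $\cA[1/t]$ over the ring of such series. We write each of these generators as $\sum_{j<p}t^jh_j^p$ and adjoin the $h_j$. The new ideal $I'$ has the same zeros in $\O^N$, and $I'\neq I$ since $I\subseteq I'^p$.

	The chain must reach $(1)$, so every zero of $g$ is lost in a step of the first kind. It thus lies in one of finitely many sets $\{h=0,\ dh\neq0\}$. By the inverse function theorem, these are covered by countably many sets $\omega(\O^{N-1}\times0)$. We restrict $g\circ\omega$ to $x_N=0$ and use induction on $N$.
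\end{proof}

We call a chart $\omega$ \emph{final} for $g$ if $g\circ\omega\in b(1+t\cA)$ for some nonzero $b\in\O$.

\begin{lemma}\label{lem:cover}
	For every $\varepsilon>0$, there is a constant $C$ such that for all $g\in\cA$ and $M\geq0$, we can cover $\O^N$ by at most $C2^{\varepsilon M}$ charts $\omega$, each of which is final for $g$ or satisfies $g\circ\omega\in t^M\cA$.
\end{lemma}
\begin{proof}
	First, fix $g$ and $\delta>0$. Composing the $j$-th chart from Lemma~\ref{lem:zeros} with multiplication of $x_{r+1},\dots,x_N$ by $t^{k_j}$, we obtain charts $\omega_j$ with $g\circ\omega_j\in t^{k_j}\cA$. Choose the $k_j$ so large that $\sum_j2^{-\varepsilon k_j}\leq\delta$. Any point at which $g$ does not vanish lies in a small ball that is a final chart. By compactness, finitely many of all these charts cover $\O^N$. They retain their properties if $g$ is changed by a multiple of a large power of $t$.

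	The series $g(a+tx)$, for $g\in\cA$ and $a\in\O^N$, lie in a compact subset of $\cA$. We split $\O^N$ into $Q^N$ balls and apply the above with $\delta=Q^{-N}/2$. This gives a constant $B$ such that, for every $g\in\cA$, we can cover $\O^N$ by at most $B$ final charts and by charts $\omega_j$ with
	\[
		g\circ\omega_j\in t^{k_j}\cA,\qquad 1\leq k_j\leq B,\qquad \sum_j2^{-\varepsilon k_j}\leq\frac12.
	\]
	Now take $C=\max(2B,2^{\varepsilon B})$ and use induction on $M$, applied to the series $t^{-k_j}g\circ\omega_j$. For $-B\leq M\leq0$, one chart suffices. For $M>0$, we need at most $B+\sum_jC2^{\varepsilon(M-k_j)}\leq C2^{\varepsilon M}$ charts.
\end{proof}

\subsection{Counting by type}

\begin{theorem}\label{thm:local}
	Let $G$ be any finite group. The numbers $d(\sigma)$ are integers with $0\leq d(\sigma)\ll c(\sigma)$, and:
	\begin{enumalpha}
	\item For fixed $\sigma$, we have $M_\sigma(Q)\ll Q^{d(\sigma)}$. If $\log_pQ$ is sufficiently divisible, there are $\gg Q^{d(\sigma)}$ totally ramified homomorphisms of type $\sigma$.
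	\item For every $\varepsilon>0$, we have $M_\sigma(Q)\ll_\varepsilon Q^{d(\sigma)+\varepsilon c(\sigma)}$, uniformly in $\sigma$ and $Q$.
	\end{enumalpha}
\end{theorem}
\begin{proof}
	Choose a filtration representing $\sigma$, with inertia group $H$ of order $e$. It determines the numbers $i(\tau)=v(\tau s-s)$ for $1\neq\tau\in H$, where $s$ is a uniformizer of the extension and $v(s)=1$. It also determines the different exponent $\delta=\sum_\tau i(\tau)\ll c(\sigma)$. Let $M=2\delta+2$. Let $W$ be the variety of tuples $(E,(\gamma_\tau)_{\tau\in H})$, where $E$ is an Eisenstein polynomial of degree $e$ over $\overline\F_p[t]/t^M$ and the $\gamma_\tau$ are polynomials in $s$ of degree less than $e$, such that in $\overline\F_p[t,s]/(t^M,E(s))$ we have
	\[
		E(\gamma_\tau)=0,\quad v(E'(\gamma_\tau))=\delta,\quad v(\gamma_{\tau'}(\gamma_\tau)-\gamma_{\tau\tau'})>\delta,\quad v(\gamma_\tau-s)=i(\tau)\textnormal{ for }\tau\neq1.
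	\]
	By Hensel's lemma, each $\gamma_\tau$ agrees modulo $s^{eM-\delta}$ with a unique root of any lift of $E$. Hence, this lift defines an $H$-extension with the given filtration. For $g\in G$ normalizing the filtration, let $W_g$ be the form of $W$ whose $\F_Q$-points are the tuples with $\Frob(E)=E$ and $\Frob(\gamma_\tau)=\gamma_{g\tau g^{-1}}$.

	Let $\varphi$ have the given filtration and send a Frobenius lift to $g$. The kernel of $\varphi$ on inertia and this lift together fix a totally ramified extension $E_0$ of $\F_Q((t))$ of degree $e$. By \cite{Ser}, the Eisenstein polynomials defining $E_0$ have measure $(1-Q^{-1})Q^{-\delta-1}/|\mathrm{Aut}(E_0)|$. Each root has $Q^\delta$ admissible approximations. Thus, $\varphi$ gives rise to $\asymp Q^r$ points of $W_g(\F_Q)$, where $r=eM-\delta-1+e\delta$. Each point arises from $O(1)$ homomorphisms, and each point of $W_1(\F_Q)$ arises from a totally ramified one. The constants here depend only on $G$. The Lang--Weil estimate now gives $d(\sigma)=\dim W-r\ll c(\sigma)$, as well as (a).

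	Each $W_g$ is open in a variety defined by equations of bounded degree in $O(M)$ variables. B\'ezout's inequality therefore gives $|W_g(\F_Q)|\leq2^{O(M)}Q^{\dim W}$. This proves (b) for all but finitely many $Q$, so we may fix $Q$.

	After a linear change of coordinates, $W_g(\F_Q)$ is a subset of $(\O/t^M)^N$ with $N=e+e^2$. The variety $W_g$ is defined by conditions on the numbers $\min(M,\operatorname{ord}_tf(x))$, for polynomials $f$ in a finite list depending only on $G$ and $Q$. These have coefficients in $\F_{Q'}[[t]]$ for some power $Q'$ of $Q$. Expand them in a basis of $\F_{Q'}$ over $\F_Q$ and apply Lemma~\ref{lem:cover} to all components in turn. We obtain $O_\varepsilon(2^{\varepsilon M})$ charts, on each of which all the above numbers are constant, even on $\overline\F_p[[t]]$-points. If such a chart meets $W_g(\F_Q)$, it therefore maps into $W_g$ geometrically, so its index is at least $NM-\dim W$. Comparing measures, we find $|W_g(\F_Q)|\ll_\varepsilon2^{\varepsilon M}Q^{\dim W}$.
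\end{proof}

\section{Torsion in class groups}

\begin{theorem}\label{thm:torsion}
	Fix $q$, an integer $N\geq2$, and a prime $\ell$. For separable extensions $L|\F_q(t)$ of degree $N$ and genus $g\to\infty$, we have $|{\Pic^0_L[\ell]}|=q^{o(g)}$.
\end{theorem}

Since $\Pic^0_L$ only grows under constant field extensions, we may assume that $\F_q$ is the constant field of $L$ and, if $\ell\neq p$, that it contains $\mu_\ell$.

\begin{proof}[Proof for $\ell=p$]
	The group $\Pic_L^0[p]$ is isomorphic to the group $V$ of regular differentials fixed by the Cartier operator $\mathcal C$. Fix $m$, and suppose that $\sum_{j<m}t^{jp^m}\omega_j=0$ with $\omega_j\in V$. Applying $\mathcal C^i$ for $0\leq i<m$ gives the Vandermonde system $\sum_j(t^{p^{m-i}})^j\omega_j=0$, so all $\omega_j$ vanish. Thus, $V^m$ embeds into a space of differentials of dimension $g+O_m(1)$ over $\F_q$. As $m$ is arbitrary, the claim follows.
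\end{proof}

\begin{proof}[Proof for $\ell\neq p$]
	Let $n=g+N$ and fix $0<\varepsilon<1$. We will choose a large integer $k$, then a much larger integer $W$, and then let $n\to\infty$. Implied constants depend only on $N$ and $\ell$.

	\step{Kummer bundles}
	Let $T$ be a set of representatives of the classes $f\in L^\times/L^{\times\ell}$ whose divisor is divisible by $\ell$ and which are $\ell$-th powers at all places above $t=0$. Then, $|T|\gg|{\Pic_L^0[\ell]}|$. Let $E_f$ be the vector bundle on $\mathbb P^1$ formed by the integral elements of $V_f:=L\cdot f^{1/\ell}$. It is the direct image of a line bundle of degree zero. It therefore has Euler characteristic $1-g$ and is a sum of $N$ line bundles with degrees in $[-n,0]$.

	A choice of $\ell$-th roots of $f$ above $0$ identifies the completed stalk of $E_f$ at $0$ with the ring of integers $\Lambda_0$ of $L\otimes\F_q((t))$. For any lattice $\Lambda$ in this algebra, let $E_f(\Lambda)$ be the bundle obtained by replacing that stalk by $\Lambda$.

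	\step{Balancing the bundles}
	The bundle $E_f(t^{-3n}\Lambda_0)$ has $q^b$ sections, where $b=1-g+3nN$. Nonzero sections vanish at $0$ to some order $i\leq3n$, and at most $q^{b-2\min(i,2n)}$ of them vanish to order $i$. Let $\Lambda$ be the kernel of a random $\F_q[[t]]$-linear map $t^{-3n}\Lambda_0\to\F_q[t]/t^{b+3}$. The expected number of nonzero sections of $E_f(\Lambda)$ is at most
	\[
		\sum_{i=0}^{3n}q^{b-2\min(i,2n)}\cdot q^{i-b-3}\leq\frac12.
	\]
	We can thus fix $\Lambda$ so that $E_f(\Lambda)$ has no nonzero sections for at least half of all $f$. Its Euler characteristic is at least $-3$, so its summands then have degrees in $[-4,-1]$. For each such $f$, choose a nonzero section $u_f$ of $E_f(t^{-4}\Lambda)$.

	Let $e=\lceil\varepsilon n\rceil$. Shrinking $T$ by a factor $q^{O(\varepsilon n)}$, we may assume that the $u_f$ are defined for all $f\in T$ and are congruent to each other modulo $t^e\Lambda$. The summands of $E_f':=E_f(t^e\Lambda)$ have degrees $-e_1,\dots,-e_N$ with $e\leq e_i\leq e+4$. It suffices to show that now $|T|\leq q^{O(\varepsilon n)}$.

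	\step{Polynomials in derivatives}
	Consider variables $y_{ij}$ of weight $j+1$, for $1\leq i\leq N$ and $0\leq j<k$. Let $\cP$ be the span of the monomials of weight at most $W$. Write $\deg_i$ for the degree in $y_{i0},\dots,y_{i,k-1}$, and let $\cI\subseteq\cP$ be the span of the monomials with $\ell\mid\deg_i$ for all $i$. Put
	\[
		D=\dim\cP,\qquad D'=\dim\cI,\qquad U=\frac W{Nk+1},\qquad H=\sum_{j<k}\frac1{j+1}.
	\]
	For $W\to\infty$, we have $D'\sim\ell^{-N}D$. Moreover, the exponent of $y_{ij}$ in a random monomial is asymptotically distributed like $W\xi_{ij}/(j+1)$, with $\xi$ uniform in the simplex $\{\xi_{ij}\geq0,\ \sum\xi_{ij}\leq1\}$. The $\xi_{ij}$ and $1-\sum\xi_{ij}$ have mean $1/(Nk+1)$, have standard deviation at most $1/(Nk+1)$, and are negatively correlated. Since $\sum_j(j+1)^{-2}$ converges, we obtain for large $W$:
	\begin{equation}\label{eq:conc}
	\parbox{0.85\textwidth}{The degree of a random monomial in any set $B$ of variables has mean $U\big(\sum_{y_{ij}\in B}\frac1{j+1}+o(1)\big)$ and standard deviation $O(U)$. The weight also has standard deviation $O(U)$.}
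	\end{equation}
	In particular, the mean total degree is $\mu\sim NHU$. As $H\to\infty$ with $k$, it is much larger than the deviations.

	Let $\partial^{[j]}$ be the Hasse derivatives with respect to $t$. They extend uniquely to separable extensions. They preserve the completed local ring $\O_x$ at every point $x$ of $\mathbb P^1$, including $\infty$, as well as its unramified extensions. An invertible affine map $\beta:y\mapsto Ay+u$ in $N$ variables induces the affine map
	\[
		\hat\beta:\ y_{\bullet j}\longmapsto\partial^{[j]}u+\sum_{j'\leq j}(\partial^{[j-j']}A)\,y_{\bullet j'}
	\]
	in $Nk$ variables, compatibly with composition. It acts on $\cP$ by $\Phi\mapsto\Phi\circ\hat\beta^{-1}$, since this substitution does not increase weights.

	\step{Bundles of polynomials}
	Let $\Omega|\F_q(t)$ be a finite separable extension containing all conjugates of $L$ and of all $f^{1/\ell}$. We normalize degrees of vector bundles on its curve by dividing by $[\Omega:\F_q(t)]$. The $N$ embeddings of $L$, together with choices of roots, give maps $\iota:V_f\to\Omega^N$.

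	For a place $z$ of $\Omega$ above $x$, let $\beta_{f,z}(y)=Ay+\iota(u_f)$, where the columns of $A$ are the images of a basis of the completed stalk of $E'_f$ at $x$. Let $\cP_f$ be the vector bundle with generic fiber $\cP\otimes\Omega$ and completed stalks $\hat\beta_{f,z}(\cP\otimes\O_z)$. This does not depend on the bases. Take bases adapted to the splitting of $E_f'$. The transition matrix at $\infty$ then preserves degrees and is triangular with respect to the weight. So the Taylor expansion at the point $p_f:=(\partial^{[j]}\iota(u_f))_{j<k}$ decomposes $\cP_f$ into homogeneous parts. Each is a successive extension of line bundles, with one line bundle of degree $\sum_ie_i\deg_i$ for each monomial. In particular, $\deg\cP_f\geq e\mu D$.

	Let $\cR\subseteq\cP_f$ be the subbundle with generic fiber $\cI\otimes\Omega$. We claim that it is independent of $f$. For $x\neq0$, the element $u_f$ lies in the stalk, so it can be omitted from $\beta_{f,z}$. Moreover, $f$ becomes an $\ell$-th power over an unramified extension of $\O_x$, which identifies the stalk with the ring of integers of $L$. For $x=0$, the stalk and the class of $u_f$ modulo the stalk are independent of $f$ by construction. These identifications respect $\iota$ up to diagonal matrices in $\mu_\ell^N$. Such matrices fix $\cI$ pointwise, so the claim follows.

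	\step{The degree of $\cR$}
	We show that
	\begin{equation}\label{eq:degR}
		\deg\cR\geq e\mu D'-O(nUD).
	\end{equation}
	Fix $z$ above $x$, let $\varpi$ be a uniformizer at $x$, and normalize $v(\varpi)=1$. By the previous paragraph, we may compute with a map $\beta(y)=Ay+u$ whose entries are conjugates of elements of completions of $L$.

	Let $\delta_x$ be the discriminant exponent of $L$ at $x$. Any integral element $\alpha$ of such a completion satisfies $v(\partial^{[j]}\alpha)\geq-2j\delta_x$. Indeed, $\alpha\mapsto\sum_j\partial^{[j]}\alpha\cdot(\varpi^{2\delta_x}s)^j$ is a ring homomorphism, and by Hensel's lemma it sends a generator of the ring of integers over $\O_x$ to an integral power series in $s$. Hence,
	\[
		v(A^{-1})\geq-c_x\qquad\textnormal{and}\qquad v(\partial^{[j]}A),\ v(\partial^{[j]}u)\geq-(j+1)c_x,
	\]
	with $c_x=2\delta_x$ for $x\neq0$ and $c_0=O(n)$. Note that $\sum_xc_x\deg(x)=O(n)$.

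	Let $\tau$ multiply each $y_{ij}$ by $\varpi^{3c_x(j+1)}$. By the above inequalities, $\hat\beta=\tau^{-1}A\nu\tau$, where $\nu$ is an integral unipotent affine map and $A$ acts on each $y_{\bullet j}$ separately. Write $A=A_1A_2A_3$, with $A_1,A_3\in\GL_N(\O_z)$ and $A_2$ diagonal with valuations in $[-c_x,c_x]$. The maps $A_1,A_3,\nu$ preserve $\cP\otimes\O_z$. The maps $\tau^{\pm1}$ and $A_2$ multiply each monomial by a scalar. By \eqref{eq:conc}, the valuations of these $D$ scalars deviate from their mean by $O(c_xUD)$ in total.

	If two lattices have elementary divisors with valuations $m_1,\dots,m_D$, then the relative length of their intersections with a $D'$-dimensional subspace lies between the sum of the $D'$ smallest and the sum of the $D'$ largest $m_i$. We apply this to the three diagonal factors of $\hat\beta$ and sum over all $z$. This gives $\deg\cR=\frac{D'}D\deg\cP_f+O(nUD)$, which implies \eqref{eq:degR}.

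	\step{Vanishing to high order}
	Let $\theta=\varepsilon/(2pN)$. Let $\cR'\subseteq\cR$ be the subbundle of polynomials that vanish to order greater than $(1-\theta)\mu$ at all the points $p_f$, and let $D''$ be its rank. Since $\cR'$ embeds into $\cP_f$, \eqref{eq:conc} gives $\deg\cR'\leq(e+4)(\mu D''+O(UD))$. The quotient $\cR/\cR'$ embeds into the sum over all $f$ of the parts of $\cP_f$ of degree at most $(1-\theta)\mu$. Its degree is therefore at most $(e+4)(1-\theta)\mu(D'-D'')$. Together with \eqref{eq:degR}, we get
	\[
		\theta(D'-D'')\leq\frac{4D'}e+O\Big(\frac D{\varepsilon H}\Big).
	\]
	Thus, $D''\geq D'/2$ if $k$ and $n$ are large.

	Consider the locus where all polynomials in $\cR'$ vanish to order greater than $(1-\theta)\mu$. It contains all $p_f$, and the degrees of its irreducible components sum to at most $W^{Nk}$. Let $X$ be a component. We claim that for some power $R\leq k$ of $p$, the projection of $X$ to the variables with $j<R$ has dimension at most $\varepsilon R$.

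	Suppose not. Choose a transcendence basis $B$ for $X$ among the variables, greedily in order of increasing $j$. For every $r\leq k$, it contains at least $\varepsilon r/p$ variables with $j<r$. By partial summation, $\sum_{y_{ij}\in B}\frac1{j+1}\geq\varepsilon H/p=2\theta NH$. By \eqref{eq:conc}, for large $k$, all but $D'/4$ of the monomials have degree at most $(1-\theta)\mu$ in the variables outside $B$. Some nonzero linear combination of these monomials lies in the generic fiber of $\cR'$. Now specialize the variables in $B$ to their values at the generic point of $X$. We obtain a nonzero polynomial of degree at most $(1-\theta)\mu$ with a zero of larger order, which is impossible.

	\step{Counting}
	The element $w_f:=(t^{3n+4}u_f)^\ell$ of $L$ determines $f$. In a basis adapted to the splitting of $E_1$, its coordinates are polynomials in $t$ of degree $O(n)$. Write them as $\sum_{r<R}t^rw_{ir}(t^R)$. The derivatives $\partial^{[j]}$ with $j<R$ are $\F_q(t^R)$-linear. So the $NR$ elements $w_{ir}(t^R)$ are fixed linear combinations of the derivatives of order less than $R$ of the conjugates of $w_f$. They are therefore fixed polynomials of degree $\ell$ in the coordinates of $p_f$ with $j<R$.

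	For $p_f\in X$, the vector $(w_{ir}(t^R))$ thus lies on a variety of dimension at most $\varepsilon R$, whose degree is bounded independently of $n$. Each of its entries takes at most $q^{O(n/R)}$ values. A variety of dimension $m$ and degree $\delta$ contains at most $\delta s^m$ points of a grid of side $s$, so $|T|\leq q^{O(\varepsilon n)}$ for large $n$.
\end{proof}

\begin{corollary}\label{cor:cheb}
	Let $\ell\neq p$, let $L|K$ be moderate and unramified outside a sparse set $\Sigma$, and let $L_\Sigma$ be the maximal elementary abelian $\ell$-extension of $L$ unramified outside $\Sigma$. Every element of $\Gal(L_\Sigma|L)$ is the Frobenius of a place of $L$ lying above a place $P\notin\Sigma$ of degree $o(n)$ that splits completely in $L$. We can make $P$ avoid any given $O(1)$ places.
\end{corollary}
\begin{proof}
	By Theorem~\ref{thm:torsion} and class field theory, the Galois extension $L_\Sigma|K$ has degree $q^{o(n)}$. As $L_\Sigma|L$ is tame, its genus is also at most $q^{o(n)}$. Its constant field has bounded degree. By the Chebotarev density theorem \cite[Proposition~6.4.8]{FJ}, for $m$ in the appropriate residue class, the number of places of degree $m$ with a given Frobenius class is at least $q^{m-o(n)}/m-q^{m/2+o(n)}$. This tends to infinity for a suitable $m=o(n)$.
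\end{proof}

\section{Embedding problems}

\subsection{Shrinking}

Let $\ell\neq p$ and let $F$ be a finite $\ell$-group. Denote the lower $\ell$-central series of a group by $\lambda_1\supseteq\lambda_2\supseteq\cdots$, so that $\lambda_{\nu+1}=\lambda_\nu^\ell[\lambda_1,\lambda_\nu]$, and choose $e\geq1$ with $\lambda_{e+1}F=1$. For a finite set $I$, let $F_I$ be the free product of copies of $F$ indexed by $I$, modulo $\lambda_{e+1}$. It is a finite $\ell$-group of exponent dividing $\ell^e$, and $F_I=F$ if $|I|=1$.

A map $\pi:I\to J$ and a subset $A\subseteq I$ define a homomorphism $\pi_A:F_I\to F_J$, which sends the $i$-th copy of $F$ identically to the $\pi(i)$-th copy if $i\in A$ and kills it otherwise.

\begin{lemma}\label{lem:shrink}
	Let $R$ be a finite set, let $\pi:I\to J$ be a map, and let $(g_k,g_k',r_k)_k$ be a finite family in $F_I\times F_I\times R$. There is a subset $A\subseteq I$ with $|I\setminus A|\leq\ell|F_J|^4|R|$ such that every triple $(g,g',r)$ with $(g,g')\neq(1,1)$ occurs a multiple of $\ell$ times among the $(\pi_Ag_k,\pi_Ag_k',r_k)$.
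\end{lemma}
\begin{proof}
	Let $(a_i)\in\{0,1\}^I$ be the indicator function of $A$. Write $(g_k,g'_k)$ as a word in elements of the copies of $F$. Its image in the group algebra $\F_\ell[F_J\times F_J]$ is a product of factors $1+a_i(x-1)$. The $|F_J|^2$-th power of the augmentation ideal is zero. So the number of occurrences of $(g,g',r)$ is given modulo $\ell$ by a polynomial $\Phi_{g,g',r}(a)$ of degree at most $|F_J|^2$. It vanishes at $a=0$ if $(g,g')\neq(1,1)$.

	The product of the polynomials $1-\Phi_{g,g',r}^{\ell-1}$ over these triples is therefore a nonzero function on $\{0,1\}^I$ of degree at most $\ell|F_J|^4|R|$. Write it as a multilinear polynomial in the variables $1-a_i$, and let $I\setminus A$ be the support of a monomial of least degree. The function does not vanish at this $A$.
\end{proof}

\subsection{Auxiliary places}

Let $L|K$ be a moderate extension containing $\mu_{\ell^2}$, with Galois group $\Delta$, unramified outside a sparse set $\Sigma$. We identify $\mu_\ell$ with $\F_\ell$ and let $\chi:\Delta\to\F_\ell^\times$ be the cyclotomic character. Let $\kappa_\alpha$ be the Kummer character of $\alpha$. If it is unramified at a place $w$, let $[\alpha/w]$ be its value at Frobenius, so that $[\gamma\alpha/\gamma w]=\chi(\gamma)[\alpha/w]$ for $\gamma\in\Delta$. We regard local characters as characters of $L_w^\times$. The Hilbert symbol $(\alpha,\beta)_w=\kappa_{\alpha,w}(\beta)$ is alternating since $-1\in L^{\times\ell}$.

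Let $Z$ be an $\F_\ell[\Delta]$-module of bounded size. Let $T$ be a sparse set of places outside $\Sigma$ that split completely in $L$, and let $y:\Gamma_L\to Z$ be a $\Delta$-equivariant homomorphism unramified outside $\Sigma\cup T$. For $P\in T$, choose a place $w_P$ above $P$ and a uniformizer $\varpi_P$. Define $z_P,f_P\in Z$ by requiring that $y_{w_P}-\kappa_{\varpi_P}z_P$ be unramified and that $f_P=y_{w_P}(\varpi_P)$.

\begin{lemma}\label{lem:repair}
	Assume that $\sum_{P\in T}z_P\otimes f_P=0$ in $Z\otimes Z$. There are a class $\eta\in H^1(K,Z)$, trivial at all places in $\Sigma$, and a negligible set $T'$ of places outside $\Sigma$ that split completely in $L$, with the following property: $y+\eta|_L$ is unramified outside $\Sigma\cup T'$, and at each place above $T'$ it has the form $\kappa_\varpi z$ for a uniformizer $\varpi$ and some $z\in Z$.
\end{lemma}
\begin{proof}
	Write $z_P=\sum_ba_{P,b}\,b$, where $b$ runs through an $\F_\ell$-basis of $Z$. Then, $\sum_Pa_{P,b}f_P=0$ for each $b$. We treat the basis vectors one after the other. For each of them, we construct an element $\alpha_b\in L^\times$ and $\ell+1$ \emph{new places} of $L$.

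	Fix $b$, and let $\Sigma'$ consist of $\Sigma$, $T$, and the places below the new places of earlier basis vectors. We consider pairs $(\alpha,w)$ such that:
	\begin{enumalpha}
	\item the place $w$ lies above a place of degree $o(n)$ outside $\Sigma'$ that splits completely in $L$;
	\item up to $\ell$-th powers, $\alpha\in L^\times$ equals $\varpi_P^{-a_{P,b}}$ at each $w_P$ and $1$ at all other places above $\Sigma'$;
	\item away from $\Sigma'$, the divisor of $\alpha$ is congruent to $w$ modulo $\ell$.
	\end{enumalpha}
	Such pairs exist, and we can in addition prescribe unit classes for $\alpha$ above a further sparse set. Indeed, collect the prescribed classes in an idele and use Corollary~\ref{cor:cheb} to find a place $w$ whose Frobenius is the inverse of its Artin symbol. Class field theory then provides $\alpha$.

	If $\rho$ is any character of $\Gamma_L$ of exponent $\ell$ unramified outside $\Sigma'$, reciprocity for $\alpha$ gives $\rho(\Frob_w)=\sum_Pa_{P,b}\,\rho_{w_P}(\varpi_P)$. Since $(\varpi,\varpi)=0$, we obtain
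	\begin{equation}\label{eq:old}
		y(\Frob_w)=0\qquad\textnormal{and}\qquad[\gamma\alpha_{b'}/w]=0\quad\textnormal{for all earlier $b'$ and all }\gamma\in\Delta.
	\end{equation}

	\step{Linking symbols}
	For pairs $(\alpha_i,w_i)$ lying above distinct places of $K$, define functions on $\Delta\setminus\{1\}$ by $c_{ij}(\gamma)=[\gamma\alpha_i/w_j]$. For any such function $u$, put $u^*(\gamma)=\chi(\gamma)u(\gamma^{-1})$. The Hilbert symbols of $\gamma\alpha_i$ and $\alpha_j$ vanish except at $w_j$ and $\gamma w_i$, so reciprocity gives $c_{ij}=c_{ji}^*$.

	We claim that $c_{jj}=u+u^*$ for some $u$. This is clear for odd $\ell$. For $\ell=2$, we need $c_{jj}(\gamma)=0$ for every involution $\gamma$. Consider the Evens norm \cite{Eve} of $\kappa_{\alpha_j}$ in $H^2(L^\gamma,\F_2)$. At a place that splits into $w$ and $\gamma w$, its invariant is $(\alpha_j,\gamma\alpha_j)_w$, by the double coset formula. This equals $c_{jj}(\gamma)$ at the place below $w_j$ and is zero otherwise. At a nonsplit place above $\Sigma'$, the norm vanishes because $\alpha_j$ is a local square. At any other nonsplit place, it is inflated from $H^2(\hat\Z,\F_2)=0$. The invariants sum to zero, so the claim follows.

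	\step{Cancelling the symbols}
	For each function $s$ of the form $u+u^*$, fix such a $u$. Let $C^s$ be the matrix indexed by $\Z/(\ell+1)\Z$ with
	\[
		C^s_{ii}=s,\qquad C^s_{i,i+1}=-u,\qquad C^s_{i+1,i}=-u^*,
	\]
	and all other entries zero. Its columns sum to zero.

	We choose pairs $(\alpha_j,w_j)$ one at a time and sort them into lists according to the value of $c_{jj}$. When choosing $\alpha_j$, we can prescribe $c_{ji}$ for all earlier $i$, through the unit classes of $\alpha_j$ at the conjugates of $w_i$. For the members $i$ of the list belonging to $s$, we prescribe the entries of the next row of $C^s$, as though $\alpha_j$ were going to join that list. The lists are disjoint, so this can be done for all $s$ at once. After boundedly many steps, some list has $\ell+1$ members, and their matrix $(c_{ij})$ is $C^s$.

	Let $\alpha_b$ be the product of the elements in this list, and take their places as the new places. Then, $\alpha_b$ satisfies (b), and $[\gamma\alpha_b/w]=0$ for all its new places $w$ and all $\gamma\neq1$.

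	Finally, let $\eta=\sum_b\mathrm{cor}_{L|K}(\kappa_{\alpha_b}b)$, and let $T'$ be the set of places below all new places. By (b), $\eta$ is trivial at $\Sigma$. We have $\eta|_L=\sum_{b,\gamma}\kappa_{\gamma\alpha_b}\cdot\chi(\gamma)^{-1}\gamma b$, which cancels the ramification of $y$ above $T$. At a new place belonging to $b$, all terms of $y+\eta|_L$ other than $\kappa_{\alpha_b}b$ vanish: by \eqref{eq:old}, by the previous paragraph, and by (b) for the later basis vectors.
\end{proof}

\subsection{Kernels of order coprime to $p$}

\begin{theorem}\label{thm:ell}
	Let a finite group $U$ act on the $\ell$-group $F$, and let $\varepsilon>0$. The following holds for all sufficiently divisible $m$. Let $\theta:\Gamma_K\to U$ be moderate and unramified outside a sparse set $S=S_1\sqcup\dots\sqcup S_m$. Let $\psi_P\in H^1(K_P,F)$ for $P\in S$, where $\Gamma_K$ acts through $\theta$. Then, there is a class $x\in H^1(K,F)$ such that:
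	\begin{enumalpha}
	\item For all but at most $\varepsilon m$ indices $i$, we have $x_P=\psi_P$ for all $P\in S_i$. For the other indices, $x_P$ is trivial for all $P\in S_i$.
	\item Outside $S$, the class $x$ is ramified only in a negligible set.
	\end{enumalpha}
\end{theorem}
\begin{proof}
	The group $U$ acts on all $F_I$, and the maps $\pi_A$ are equivariant. A \emph{solution of level $\nu$} on $I$ consists of a set $\Sigma\supseteq S$ with $\Sigma\setminus S$ negligible, a cocycle $x:\Gamma_K\to F_I/\lambda_\nu$ unramified outside $\Sigma$, and classes $\tilde\psi_P\in H^1(K_P,F_I)$ lifting $x_P$ for all $P\in\Sigma$. We start at level $1$ with $I=\{1,\dots,m\}$ and $\Sigma=S$, placing $\psi_P$ in the $i$-th copy of $F$ for $P\in S_i$.

	To \emph{shrink} means to choose a map $\pi:I\to J$ with fibers of equal size and to push all data forward along a map $\pi_A$ provided by Lemma~\ref{lem:shrink}. We will show that the level can be raised by one after shrinking three times. This suffices. Indeed, let the last of the $3e+1$ index sets be a point, and choose the others in reverse order, each so large that the corresponding step discards at most a fraction $\varepsilon/(3e)$ of the indices. A solution of level $e+1$ on a point then satisfies (a) and (b).

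	Given a solution of level $\nu$, let $Z=\lambda_\nu F_I/\lambda_{\nu+1}F_I$ and $Z^*=\Hom(Z,\mu_\ell)$. Let $L_0$ be the field cut out by $\theta$ with $\mu_{\ell^{e+1}}$ adjoined, and let $L\supseteq L_0$ be the field cut out in addition by $x$. It is moderate, since $L|L_0$ is tame. We use the same letters for the corresponding objects after shrinking.

	\step{Killing a linear form}
	Any linear form on $H^1(L|K,Z^*)$ can be written on cocycles as $y\mapsto\sum_k\langle y(\gamma_k),z_k\rangle$ with $\gamma_k\in\Gamma_K$ and $z_k\in Z$. After shrinking, it induces the form $y\mapsto\sum_k\langle y(\gamma_k),\pi_Az_k\rangle$ on the new group $H^1(L|K,Z^*)$. Here, $y(\gamma_k)$ depends only on $\pi_Ax(\gamma_k)$ and $\gamma_k|_{L_0}$. Apply Lemma~\ref{lem:shrink} with $R=\Gal(L_0|K)$, of order at most $\ell^{e+1}|U|$, to lifts of the triples $(x(\gamma_k),z_k,\gamma_k|_{L_0})$. The induced form is then zero.

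	\step{Lifting}
	The obstruction in $H^2(K,Z)$ to lifting $x$ to $F_I/\lambda_{\nu+1}$ is locally trivial everywhere, because unramified classes always lift. By Poitou--Tate duality \cite[\S8.6]{NSW}, the group of locally trivial classes in $H^2(K,Z)$ is naturally dual to the group of locally trivial classes in $H^1(K,Z^*)$. The latter is contained in $H^1(L|K,Z^*)$. After shrinking once, the obstruction therefore vanishes, and we obtain a lift $x'$.

	\step{Correcting the local classes}
	As $Z$ is central, there are classes $\xi_P\in H^1(K_P,Z)$, almost all zero, such that the twist of $x'_P$ by $\xi_P$ is the reduction of $\tilde\psi_P$ for $P\in\Sigma$ and is unramified for $P\notin\Sigma$. By Poitou--Tate duality, there is a global class that equals $\xi_P$ on $\Sigma$ and differs from $\xi_P$ by unramified classes elsewhere if and only if the linear form
	\[
		y\longmapsto\sum_P\mathrm{inv}_P(\xi_P\cup y_P)
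	\]
	vanishes on all $y\in H^1(K,Z^*)$ unramified outside $\Sigma$. After shrinking a second time, this form vanishes on $H^1(L|K,Z^*)$. It then depends only on $y|_L$, so it equals $\sum_b\langle y(\gamma_b),b\rangle$ for a basis $(b)$ of $Z$ and elements $\gamma_b\in\Gal(L_\Sigma|L)$.

	By Corollary~\ref{cor:cheb}, the $\gamma_b$ are Frobenius elements above a negligible set $T$ of distinct split places. At these places, we add the ramified classes $\pm\kappa_\varpi b$ to the $\xi_P$, with the sign that makes the form vanish. After twisting by the resulting global class, $x'$ agrees with the $\tilde\psi_P$ on $\Sigma$ and is unramified outside $\Sigma\cup T$.

	\step{Making the new ramification cyclic}
	The restriction of $x'$ to $\Gamma_L$ is an equivariant homomorphism $y:\Gamma_L\to Z$. We shrink a third time, applying Lemma~\ref{lem:shrink} to lifts of the pairs $(z_P,f_P)_{P\in T}$. Then, $\sum_Pz_P\otimes f_P=0$. We twist $x'$ by the class $\eta$ from Lemma~\ref{lem:repair} and replace $\Sigma$ by $\Sigma\cup T'$. For $P\in T'$, the group $\Gamma_{K_P}$ acts trivially and $x'_P=\kappa_\varpi z$. Since $\mu_{\ell^e}\subseteq K_P$, the Kummer character of $\varpi$ of order $\ell^e$ lifts $x'_P$ to $F_I$. We have obtained a solution of level $\nu+1$.
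\end{proof}

\subsection{Kernels of exponent $p$}

Let $M$ be an elementary abelian normal $p$-subgroup of a finite group $G$. We write $\wp$ for the map induced by $a\mapsto a^p-a$ on $M\otimes_{\F_p}E$, for any $\F_p$-algebra $E$.

\begin{lemma}\label{lem:local-lift}
	Every $\theta:\Gamma_{K_P}\to G/M$ with last jump at most $v$ has a lift to $G$ whose last jump is bounded in terms of $G$ and $v$.
\end{lemma}
\begin{proof}
	The field $E$ cut out by $\theta$ has bounded different, so it contains an element of trace $1$ with bounded pole order. Averaging with this element, we see that every cocycle of $\Gal(E|K_P)$ of positive degree with values in $M\otimes E$ and bounded pole orders is the coboundary of a cochain with bounded pole orders. Apply this to the $2$-cocycle $c$ of the embedding problem, to get $c=\partial b$, and then to the $1$-cocycle $\wp(b)$, to get $\wp(b)=\partial a$. Choose $u$ over the separable closure with $\wp(u)=a$. The cochain $b-\partial u$ takes values in $M$ and has coboundary $c$. It defines a lift that factors through $E(u)$, and this field has bounded discriminant exponent.
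\end{proof}

\begin{lemma}\label{lem:p}
	Let $\theta:\Gamma_K\to G/M$ be moderate and unramified outside a sparse set $\Sigma$, and let $\psi_P$ be a lift of $\theta_P$ for each $P\in\Sigma$. There is a lift $\varphi$ of $\theta$ with $\varphi_P$ conjugate to $\psi_P$ for all $P\in\Sigma$, which is ramified at no more than one further place. This place has degree $o(n)$, and the last jump there is at most $1$.
\end{lemma}
\begin{proof}
	Let $L$ be the field cut out by $\theta$, and let $V=(M\otimes L)^{\Gal(L|K)}$. Then, $H^1(K,M)=V/\wp(V)$, and similarly for $V_P=V\otimes_KK_P$. For $P\notin\Sigma$, let $V_P^0\subseteq V_P$ be the lattice of integral elements. It represents unramified classes.

	The differentials on $L$ that are fixed by the Cartier operator and regular outside $\Sigma$ have simple poles with residues in $\F_p$. By Theorem~\ref{thm:torsion}, there are $q^{o(n)}$ of them. Each nonzero one has $O(n)$ zeros. So there is a place $P'\notin\Sigma$ of degree $o(n)$ above which none of the nonzero ones vanishes. We claim that
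	\[
		V\otimes\mathbb A_K=V+\wp(V\otimes\mathbb A_K)+\varpi_{P'}^{-1}V_{P'}^0+\prod_{P\notin\Sigma}V_P^0.
	\]
	The right-hand side is an open subgroup. A character that is trivial on $V$ is given, via the residue pairing, by an element of $M^\vee\otimes\Omega_L$. The Cartier operator is adjoint to the $p$-th power map. If the character is also trivial on the other summands, the components of this element are therefore fixed by the Cartier operator, vanish above $P'$, and are regular outside $\Sigma$. Hence, they are zero, which proves the claim.

	Since $H^2(K,M)=0$, there is some lift of $\theta$. Choose local classes, almost all zero, that twist it into $\psi_P$ for $P\in\Sigma$ and into an unramified homomorphism for $P\notin\Sigma$. By the claim, some global class agrees with them, up to unramified classes outside $\Sigma$ and a class with a simple pole at $P'$. We twist by this global class.
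\end{proof}

\section{Prescribing local extensions}

\begin{theorem}\label{thm:grunwald}
	Let $G$ be a finite solvable group and let $v\geq0$. There is a number $v'$ such that the following holds for every $\varepsilon>0$ and all sufficiently divisible $m$. Let $S=S_1\sqcup\dots\sqcup S_m$ be a sparse set of places whose completions contain all roots of unity of order at most $|G|^2$ in $\overline\F_p$. For $P\in S$, let $\psi_P:\Gamma_{K_P}\to G$ be totally ramified with last jump at most $v$. Then, there is a sub-$G$-extension $\varphi$ of $K$ such that:
	\begin{enumalpha}
	\item For all but at most $\varepsilon m$ indices $i$, the map $\varphi_P$ is conjugate to $\psi_P$ for all $P\in S_i$.
	\item Outside $S$, the map $\varphi$ is ramified only in a negligible set.
	\item All last jumps of $\varphi$ are at most $v'$.
	\end{enumalpha}
\end{theorem}
\begin{proof}
	We use induction on $|G|$. For the trivial group, there is nothing to show.

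	Assume first that $G$ has a nontrivial normal $p$-subgroup, and hence a nontrivial elementary abelian one, say $M$. The induction hypothesis gives $\theta:\Gamma_K\to G/M$. At the places covered by (a), we lift $\theta_P$ to a conjugate of $\psi_P$. At the other places that lie in $S$ or ramify in $\theta$, we use Lemma~\ref{lem:local-lift}. The result then follows from Lemma~\ref{lem:p}.

	Now assume that there is no such subgroup. The Fitting subgroup of a nontrivial solvable group is not contained in its Frattini subgroup. So $G=FU$ for a normal $\ell$-subgroup $F$ with $\ell\neq p$ and a proper subgroup $U$. The kernel of the surjection $F\rtimes U\to G$ is an $\ell$-group.

	We lift each $\psi_P$ to $F\rtimes U$. Its image $H$ is an extension of a cyclic group $C$ of order coprime to $p$ by a $p$-group. Let $\tilde H\subseteq F\rtimes U$ be a minimal subgroup surjecting onto $H$. By the Frattini argument and minimality, $\tilde H$ has a normal Sylow $p$-subgroup with a cyclic quotient $\tilde C$. Thus, $\tilde H=H\times_C\tilde C$. The totally ramified character $\Gamma_{K_P}\to C$ is a Kummer character of a uniformizer, so it lifts to $\tilde C$ by the assumption on roots of unity. This gives a lift $\tilde\psi_P:\Gamma_{K_P}\to\tilde H$ with the same last jump. It is totally ramified by the minimality of $\tilde H$.

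	Apply the induction hypothesis, with $\varepsilon/2$, to the projections of the $\tilde\psi_P$ to $U$. We obtain $\theta:\Gamma_K\to U$. At the places covered by (a), a conjugate of $\tilde\psi_P$ lifts $\theta_P$ and therefore defines a class in $H^1(K_P,F)$. We add the places outside $S$ that ramify in $\theta$ to $S_1$, and we prescribe the trivial class at all remaining places of the $S_i$. Theorem~\ref{thm:ell}, with $\varepsilon/2$, yields a lift $\Gamma_K\to F\rtimes U$ of $\theta$. It has the same last jumps as $\theta$ because $\ell\neq p$. We let $\varphi$ be its composition with $F\rtimes U\to G$.
\end{proof}

\section{Asymptotics}

\begin{lemma}\label{lem:upper}
	If $G$ is solvable and $h$ is a height function, there are at most $q^{a(h)n+o(n)}$ sub-$G$-extensions $\varphi$ with $h(\varphi)\leq n$.
\end{lemma}
\begin{proof}
	Fix the set of ramified places and the maps $\varphi_P$ at these places. We claim that this leaves at most $q^{o(n)}$ possibilities for $\varphi$. Let $M$ be a minimal normal subgroup of $G$. By induction, we may fix $\varphi$ modulo $M$. The field $L$ it cuts out has genus $O(n)$, since $h\gg c$. Two lifts with the same local data differ by a cocycle whose restriction to $\Gamma_L$ is unramified everywhere. By Theorem~\ref{thm:torsion}, the number of such cocycles is $\ll|{\Hom(\Pic_L,M)}|=q^{o(n)}$.

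	For any $s>a(h)$, the number of sub-$G$-extensions in question is therefore at most
	\[
		q^{sn+o(n)}\prod_P\Big(1+\sum_{\sigma\in\T}M_\sigma(Q_P)\,Q_P^{-sh(\sigma)}\Big).
	\]
	By Theorem~\ref{thm:local}(b), there is an $\eta>0$ such that each summand is $\ll Q_P^{-1-\eta c(\sigma)}$. All jumps lie in $\frac1{|G|}\Z$, so the number of types with $c(\sigma)\leq B$ grows at most polynomially in $B$. Hence, the product converges.
\end{proof}

\begin{theorem}[cf.\ Theorems~\ref{thm:intro} and~\ref{thm:intro-multi}]\label{thm:main}
	Let $G$ be a nontrivial finite solvable group, let $h_1,\dots,h_r$ be height functions, and let $x\in\R_{>0}^r$. The number of regular $G$-extensions $\varphi$ of $K$ with $h_j(\varphi)\leq x_jn$ for all $j$ is $q^{A(x)n+o(n)}$. The same holds for sub-$G$-extensions.
\end{theorem}
\begin{proof}
	We bound the number of sub-$G$-extensions from above and the number of regular $G$-extensions from below.

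	\step{Upper bound}
	The function $A$ is finite, positive, nondecreasing, concave, and homogeneous of degree one on $\R_{>0}^r$. So there is a nonzero $s\in\R_{\geq0}^r$ with $A(x')\leq\sum_js_jx_j'$ for all $x'$, with equality at $x$. Taking $x'=(h_j(\sigma))_j$, we see that the height function $h=\sum_js_jh_j$ satisfies $a(h)\leq1$. Our extensions have $h(\varphi)\leq A(x)n$, so Lemma~\ref{lem:upper} applies.

	\step{Lower bound}
	Choose a finite set $J\subseteq\T$ and numbers $y_\sigma>0$ with $\sum_{\sigma\in J}h_j(\sigma)y_\sigma<x_j$ for all $j$. We can make $A':=\sum_{\sigma\in J}(1+d(\sigma))y_\sigma$ arbitrarily close to $A(x)$.

	Every cyclic group is the image of a totally ramified homomorphism with bounded last jump, at any place of sufficiently divisible degree. Let $v$ bound these jumps for the cyclic subgroups of $G$, as well as the last jumps of the types in $J$. Take $v'$ from Theorem~\ref{thm:grunwald}. Let $B$ be the maximum of the $h_j$ on the finitely many types with last jump at most $v'$. Now fix a small $\varepsilon>0$ and a corresponding $m$.

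	For $\sigma\in J$, choose a sufficiently divisible integer $n_\sigma=y_\sigma n/m+O(1)$. We let each of the disjoint sets $S_i$ consist of:
	\begin{enumalpha}
	\item for each $\sigma\in J$, an arbitrary place of degree $n_\sigma$, with an arbitrary totally ramified homomorphism of type $\sigma$;
	\item for each cyclic subgroup of $G$, a fixed place, with a fixed totally ramified homomorphism onto that subgroup.
	\end{enumalpha}
	By Theorem~\ref{thm:local}(a) and the prime number theorem for $K$, there are $q^{A'n/m+o(n)}$ choices for each $i$, and $q^{A'n+o(n)}$ choices altogether. For each of them, Theorem~\ref{thm:grunwald} provides a sub-$G$-extension $\varphi$.

	At least one set $S_i$ keeps its prescribed behavior. The image of the geometric Galois group therefore meets every conjugacy class of $G$. It is then all of $G$, so $\varphi$ is a regular $G$-extension. For small $\varepsilon$ and large $n$, we have
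	\[
		h_j(\varphi)\leq n\sum_{\sigma\in J}h_j(\sigma)y_\sigma+\varepsilon Bn\sum_{\sigma\in J}y_\sigma+o(n)\leq x_jn.
	\]
	Finally, $\varphi$ is ramified at $O(1)$ places. Up to $O(1)$ possibilities, it thus determines our choices for all but $\varepsilon m$ indices $i$. Each $\varphi$ therefore arises at most $q^{\varepsilon A'n+o(n)}$ times, and we obtain at least $q^{(1-\varepsilon)A'n-o(n)}$ distinct regular $G$-extensions. Letting $\varepsilon\to0$ and $A'\to A(x)$ completes the proof.
\end{proof}

\end{document}
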